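\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Lem}{Lemma}
\newtheorem{Prop}{Proposition}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Note}{Note}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Embedded analytic Weingarten surfaces]
{Embedded analytic Weingarten surfaces of every genus in hyperbolic 3-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

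\begin{abstract}
For every $g\geq2$ we construct a closed embedded real analytic surface of
genus $g$ in hyperbolic 3-space whose principal curvatures satisfy
$P(\lambda_1)+P(\lambda_2)=0$ for a non-constant polynomial $P$. The same holds
in Euclidean space and in a hemisphere. Thus every closed orientable surface
occurs as an embedded analytic Weingarten surface.

By Alexandrov's theorem such a relation cannot be elliptic. Our surfaces are
spheres pierced by $g$ long parallel necks, along which the equation changes
type many times. The main tool is a Nash--Moser theorem for fully nonlinear
equations of Tricomi type on an annulus.
\end{abstract}

\maketitle

A surface in a 3-dimensional space form is \emph{Weingarten} if its principal
curvatures $\lambda_1\geq\lambda_2$ are functionally related. Georgiou and
Guilfoyle \cite{GG} characterized this condition locally in $\HH^3$: away from
umbilics, it says that the normal congruence is flat in the neutral K\"ahler
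metric of the space $\mathbb{L}(\HH^3)$ of oriented geodesics. Here we address
the corresponding global question: which closed surfaces can be embedded as
Weingarten surfaces?

Smooth examples of any genus can be patched together from surfaces of
revolution and tubes. The question is therefore one about real analytic
surfaces, whose study goes back to Hopf \cite{Hopf1,Hopf2}. Voss \cite{Voss}
proved that an analytic Weingarten sphere in $\R^3$ is a surface of revolution;
see \cite{KS,FM,GR,Cheng} for later work in genus zero. Alexandrov \cite{Alex}
proved that a closed embedded surface satisfying an elliptic relation is a round
sphere, and his method applies in $\R^3$, in $\HH^3$ and in a hemisphere
\cite{Kor}. The constant mean curvature surfaces of Wente \cite{Wente} and
Kapouleas \cite{Kap1,Kap2} realize every positive genus in $\R^3$, but they
intersect themselves. As far as we know, the only closed embedded analytic
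Weingarten surfaces previously found in $\R^3$ or $\HH^3$ are surfaces of
revolution and tubes about closed curves. These have genus 0 or 1.

We show that there is no restriction on the genus, even if the relation is
required to be algebraic:

\vspace{0.2in}
\noindent{\bf Main Theorem}:

{\it Let $g\geq2$. There exist a closed connected embedded real analytic surface
$S\subset\HH^3$ of genus $g$ and a real polynomial $P$ such that
\[
P(\lambda_1)+P(\lambda_2)=0\qquad\mbox{and}\qquad P'(\lambda_2)>0
\]
at every point of $S$. The same is true in $\R^3$ and in an open hemisphere of
$\mathbb{S}^3$.}

\vspace{0.2in}

The relation is a polynomial in the mean and Gauss curvatures. The inequality
says that the pairs $(\lambda_1,\lambda_2)$ lie on the regular part of the curve
which it defines.

The surface resembles a ball through which $g$ thin parallel holes have been
drilled, close to a diameter. Outside the holes its mean curvature is almost
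constant. Inside each hole the equation is alternately elliptic and hyperbolic.
In a hyperbolic annulus the characteristics bounce between two closed curves,
and this produces small divisors. We give their return map a quadratic
irrational rotation number, and keep it fixed by adjusting one parameter in $P$
for each annulus.

Several ingredients come from elsewhere. Adjusting a parameter to fix a rotation
number is Moser's device \cite{Moser}, and we use approximate inverses in the
manner of Zehnder \cite{Zehnder} and Hamilton \cite{Ham}. Badly approximable
frequencies were used to invert a wave operator in \cite{McK}. Lower order terms
are removed by conjugation, as in \cite{IP,BBM}. Attaching catenoidal necks under
a balancing condition is familiar from \cite{Kap1,MP}. The new points are the
small divisor theory across a change of type, and a neck on which this theory is
uniform in the length.

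Section 1 describes surfaces of revolution through their normal lines. In
Section 2 we solve the Dirichlet problem on one annulus of mixed type, and in
Section 3 we build the necks. The Main Theorem is proved in Section 4, and the
last section records its consequences.

\section{Geometric Background}

Until the last step of the proof we work in $\R^3$, with cylindrical coordinates
$(r,\theta,z)$. Given a function $p(x)$, consider the lines through the points
$(0,0,x)$ with directions $(\cos\theta,\sin\theta,p(x))$. The surfaces
orthogonal to this congruence are
\begin{equation}\label{e:surf}
r=\frac{R}{\sqrt{1+p^2}},\qquad z=x+rp,\qquad\mbox{where}\quad
R'=-\frac{p}{\sqrt{1+p^2}}.
\end{equation}
Indeed $z'=(1+rp')/(1+p^2)$ and $r'=-pz'$. We always assume that $R>0$ and
$1+rp'>0$. We use $(x,\theta)$ as coordinates and the normal which points
towards the axis. The principal curvatures are then
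\begin{equation}\label{e:curv}
\lambda_1=\frac1R,\qquad\qquad\lambda_2=\frac{rp'}{1+rp'}\,\lambda_1 .
\end{equation}
If $p>0$ then $\lambda_1'>0$, so the surface satisfies a smooth relation
$P_0(\lambda_1)+\lambda_2=0$.

Let $E$ be a rotationally symmetric vector field along the surface, tangent to
the meridian planes, with the same normal component as $\partial_r$. Nearby
surfaces are obtained by displacements $\phi E$.

\begin{Prop}\label{p:lin}
The linearization of $P_0(\lambda_1)+\lambda_2$ at $\phi=0$ is $AL$, where
$A=-(1+p^2)^{-3/2}(z')^{-2}$ and
\[
L=\partial_x^2+b(x)(\partial_\theta^2+1),\qquad\qquad b=-p''/p .
\]
\end{Prop}

\begin{proof}
The linearization depends only on the normal component of the displacement. By
symmetry it has the form
$A(\partial_x^2+b_1\partial_x+b_2\partial_\theta^2+b_0)$, and $A$ is read off
from $\lambda_2=-r_{zz}(1+r_z^2)^{-3/2}$. A horizontal translation, a rotation
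about a horizontal axis and the vertical translation give the elements
$\cos\theta$, $x\cos\theta$ and $p$ of its kernel. Hence $b_2=b_0$, $b_1=0$ and
$b_0=-p''/p$.
\end{proof}

Thus the equation is elliptic where $p''<0$ and hyperbolic where $p''>0$. On the
$n$th Fourier mode $L$ acts as $L_n=\partial_x^2-(n^2-1)b$. We write
$\Pi_0$, $\Pi_{\leq1}$ and $\Pi_{\geq2}$ for the projections onto the modes
$n=0$, $|n|\leq1$ and $|n|\geq2$. For functions of two variables, \emph{even} and
\emph{odd} refer to the angular variable.

\begin{Note}\label{n:cat}
On the lower half of a catenoid with waist radius $r_0$ we have
\[
r=r_0\cosh s,\qquad z={\rm const}-r_0s,\qquad p=\sinh s,\qquad p'=-\frac1{2r},
\]
where $s>0$. So $p''<0$, and $|x|\asymp r^2$, $b\asymp r^{-4}$ as $r\to\infty$.
The Jacobi operator is a multiple of
$\partial_s^2+\partial_\theta^2+2\,{\rm sech}^2s$, acting on $\phi/\cosh s$.
Therefore $L_nv=0$ has solutions asymptotic to $r^{1\pm n}$ if $n\geq1$, and to
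$r$ and $r\log r$ if $n=0$.
\end{Note}

\section{Equations of Mixed Type on an Annulus}

Throughout this section $b=2(x^2-1)$. For $0<\delta<1/100$ put
\[
I_k=[-1-k\delta,\,1+k\delta].
\]
We assume that no non-zero solution of any of the equations $L_nv=0$ vanishes at
both ends of $I_4$. Such a solution is even or odd in $x$, so only countably many
$\delta$ are excluded.

\subsection{The model operator}

Let $\omega(x)=\max(|x|-1,0)$ and $\langle n\rangle=\max(|n|,1)$.

\begin{Lem}\label{l:osc}
There are constants $C,c>0$, independent of $n$, such that:
\begin{enumerate}
\item[(a)] If $L_nv=f+\langle n\rangle^{-1}h'$ on $I_4$ and $v=0$ on
$\partial I_4$, then in $L^2(I_4)$
\[
\|v\|+\langle n\rangle^{-1}\|v'\|+\langle n\rangle\|\omega^4v'\|
+\langle n\rangle^2\|\omega^4v\|\leq C(\|f\|+\|h\|).
\]
\item[(b)] If $n$ is large and $L_nv=0$ on $I_2$, then
$\max_{I_1}|v|\leq Ce^{-cn}\max_{\partial I_2}|v|$.
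\end{enumerate}
\end{Lem}

\begin{proof}
By the choice of $\delta$, (a) holds for each fixed $n$, so let $n$ be large.
Put $k=\sqrt{2(n^2-1)}$. On $L^2(\R)$ the operator $-L_n$ is a harmonic
oscillator, with eigenvalues $k(2m+1-k)$ for $m=0,1,2,\dots$ Since $k^2$ is an
even integer, $|(2m+1)^2-k^2|\geq1$, and so every eigenvalue has modulus at least
$1/3$. With integration by parts and duality this gives, on $L^2(\R)$,
\begin{equation}\label{e:osc}
\|L_n^{-1}\|\leq3,\qquad\qquad
\|\partial_xL_n^{-1}\|=\|L_n^{-1}\partial_x\|\leq Cn .
\end{equation}

For (a), put $N=\|f\|+\|h\|$ and $X=n\|\omega^3v'\|+n^2\|\omega^{7/2}v\|$.
Testing the equation with $\omega^6\bar v$ gives
$n^{-2}X^2\leq Cn^{-2}X(\|v\|+N)$. Thus $X\leq C(\|v\|+N)$, and the $H^1$ norm of
$v$ on $I_4\setminus I_1$ is at most $Cn^{-1}(\|v\|+N)$. Cut $v$ off in
$I_4\setminus I_1$ and apply (\ref{e:osc}). We get
$\|v\|\leq CN+Cn^{-1}\|v\|$, and hence $\|v\|+X\leq CN$. Testing with $\bar v$
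bounds $n^{-1}\|v'\|$.

For (b), we have $|v|''\geq c^2n^2|v|$ on $I_2\setminus I_1$. After decreasing
$c$, it follows that $|v|+|v'|\leq Ce^{-cn}\max_{I_2}|v|$ on the middle thirds
of these two intervals. Cutting off there and using (\ref{e:osc}) gives
$\max_{I_1}|v|\leq Cne^{-cn}\max_{I_2}|v|$. For large $n$ the last maximum is
therefore attained on $\partial I_2$, by convexity.
\end{proof}

\subsection{The linear problem}

We use the language of tame maps from \cite{Ham}. Fix $0<\sigma<1/4$. Let
$\cA(I)$ be the space of smooth complex functions on
$I\times\{y\in\mathbb{C}/2\pi\mathbb{Z}:|{\rm Im}\,y|\leq\sigma\}$ which are
holomorphic in $y$, graded by the $C^k$ norms $\|\cdot\|_k$. The Fourier
multiplier $e^{\sigma|n|}$ is a tame isomorphism from $\cA(I)$ to
$C^\infty(I\times S^1)$. So $\cA(I)$ is a tame space, and tame linear operators
on smooth functions which commute with translations in $y$ act tamely on it. An
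example is Seeley's extension in the variable $x$ \cite{Seeley}. We denote it by
$\cE:\cA(I_0)\to\cA(I_4)$, and cut it off so that $\cE f=0$ near $\partial I_4$.

Define
\begin{gather*}
\cC(\alpha,\beta)=(2\beta_x+2b\alpha_y,\;2b\beta_y-2b\alpha_x-b'\alpha),\\
[h]=\int_{-1}^1\int_0^{2\pi}\frac{h}{\sqrt{1-x^2}}\,dy\,dx .
\end{gather*}

\begin{Lem}\label{l:coh}
The equation $\cC(\alpha,\beta)=(h_1,h_2)$ is solvable in $\cA(I_0)^2$ iff
$[h_2]=0$. There is a tame linear solution operator which respects reality and
the reflection $y\mapsto-y$.
\end{Lem}

\begin{proof}
It is enough to work with real $y$. Put $x=\cos\varphi$ and
$w=\sqrt2\sin\varphi$, so that $b=-w^2$. By Whitney's theorem on even functions,
$\gamma=\beta+w\alpha$ identifies smooth pairs $(\alpha,\beta)$ with smooth
functions on the torus with coordinates $(\varphi,y)$. The equation becomes
\[
-(2\sqrt2\,\partial_\varphi+4\sin^2\varphi\,\partial_y)\gamma=wh_1+h_2 .
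\]
In the coordinates $\varphi$ and $y'=y+\sin(2\varphi)/(2\sqrt2)$, the vector
field is $2\sqrt2\,\partial_\varphi+2\partial_{y'}$. Its slope is Diophantine.
So there is a solution iff the right hand side has mean zero, that is, iff
$[h_2]=0$. We take the solution of mean zero. The pure $y$-derivatives of
$\alpha$ and $\beta$ are then bounded with a fixed loss of derivatives.

For the $x$-derivatives we return to the equations. On $[0,1]$, with $w\geq0$,
they give
\[
\beta_x=\tfrac12h_1-b\alpha_y,\qquad\qquad
\alpha=-\frac1w\int_x^1\Big(w\beta_y+\frac{h_2}{2w}\Big)dx' .
\]
The substitution $1-x'=s(1-x)$ shows that $f\mapsto w^{-1}\int_x^1f/w$ and
$f\mapsto w^{-3}\int_x^1wf$ are bounded on each $C^k[0,1]$. The derivative of
$w^{-1}\int_x^1wf$ is $-f+\frac12b'w^{-3}\int_x^1wf$, so this operator maps
$C^k$ to $C^{k+1}$. The same holds on $[-1,0]$. Thus each $x$-derivative of
$(\alpha,\beta)$ costs one $y$-derivative, and the solution is tame.
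\end{proof}

\begin{Prop}\label{p:linear}
Let
\[
\cL=\partial_x^2+b(\partial_y^2+1)+c_0+c_1\partial_x+c_2\partial_y
+c_3\partial_x\partial_y+c_4\partial_y^2 ,
\]
where $\mathbf{c}=(c_0,\dots,c_4)\in\cA(I_4)^5$ is near zero, $c_2$ is odd, and
$c_3=c_4=0$ for $x\in I_0$. Then the Dirichlet problem for $\cL v=f$ has a unique
solution in $\cA(I_4)$. It is a smooth tame function of $\mathbf{c}$, $f$ and the
boundary values.
\end{Prop}

\begin{proof}
We may take the boundary values to be zero. We use the Hilbert norm
$(\sum e^{2\sigma|n|}\|v_n\|_{L^2}^2)^{1/2}$, for which multiplication by an
element of $\cA(I_4)$ is bounded. Put $D=\partial_y+\Pi_0$ and $U=(Dv,v_x)$. The
problem becomes a first order system $\cS U=(0,f)$, with $U_1=0$ on
$\partial I_4$. Let $\cS_0$ be the system for $\mathbf{c}=0$. It equals
$\partial_x-MD$ plus a translation invariant operator of order $-1$ in $y$, and
$\cS=\cS_0-N+\mathcal{R}$, where
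\[
M=\begin{pmatrix}0&1\\-b&0\end{pmatrix},\qquad
N=\begin{pmatrix}0&0\\-c_2&-c_1\end{pmatrix},\qquad
\mathcal{R}=B_1D^{-1}+B_2\,\omega^4D .
\]
Here, for every $k\geq0$, the $k$-fold commutators of $B_1$ and $B_2$ with
$\partial_y$ have norm at most $C_k\|\mathbf{c}\|_{k+k_0}$, with $k_0$ fixed. We
call an operator $\mathcal{R}$ of this form \emph{negligible}.

If $\cS_0U=(h,f)$, then $v=D^{-1}U_1$ satisfies $Lv=f+D^{-1}h_x$, and
$U_2=v_x-D^{-1}h$. By Lemma \ref{l:osc}(a), the operators $D^{-1}\cS_0^{-1}$ and
$\omega^4D\cS_0^{-1}$ are bounded. It remains to remove $N$.

Let $\Gamma=\beta+\alpha M$. Since $e^\Gamma$ commutes with $M$, conjugation by
$e^\Gamma$ replaces $N$, up to negligible terms, by
\[
\tilde N=e^{-\Gamma}(Ne^\Gamma+M\partial_ye^\Gamma-\partial_xe^\Gamma).
\]
From $e^{-\Gamma}\partial_xe^\Gamma=\int_0^1e^{-s\Gamma}\Gamma_xe^{s\Gamma}ds$
and $M^2=-b$ we find
\[
(\tr\tilde N,\;\tr M\tilde N)=-(c_1,c_2)-\cC(\alpha,\beta).
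\]
As $c_2$ is odd, $[c_2]=0$. So we can choose $\alpha,\beta$ by Lemma
\ref{l:coh}, and extend them by $\cE$, to make both traces vanish over $I_0$.
There we have
\[
\tilde N=\begin{pmatrix}n_1&n_2\\bn_2&-n_1\end{pmatrix}=G_1M-MG_1,\qquad
G_1=\begin{pmatrix}0&0\\-n_1&-n_2\end{pmatrix}.
\]
Extend $G_1$ by $\cE$ and put $G=e^\Gamma(1+G_1D^{-1})$. The terms of order zero
in $\cS G-G\cS_0$ now cancel over $I_0$, so this operator is negligible.

It follows that $\cS G\cS_0^{-1}=1+B$, where $B$ and its commutators satisfy the
same kind of bounds as $B_1$ and $B_2$. For small $\mathbf{c}$ the operators
$1+B$ and $G$ are invertible, and $G$ is the identity near $\partial I_4$. This
gives existence and uniqueness. Commuting with $\partial_y^k$ and interpolating,
we get
\[
\|\partial_y^kU\|\leq C_k\big(\|f\|_{k+k_1}
+\|\mathbf{c}\|_{k+k_1}\|f\|_{k_1}\big)
\]
with $k_1$ fixed. The system expresses each $x$-derivative of $U$ through one
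$y$-derivative, so the inverse is tame. It is continuous by the resolvent
identity, and hence smooth tame \cite[II.3.1.1]{Ham}.
\end{proof}

\subsection{The nonlinear problem}

A second order operator $\cF(\phi,\mu)$ depending on a real parameter $\mu$ is a
function of $x$, $\theta$, the 2-jet of $\phi$, and $\mu$. Let $\cU$ be the
product of a complex neighbourhood of $I_5$, the strip $|{\rm Im}\,\theta|<1$,
and a polydisc about the origin in the remaining variables. Let $\cB$ be the
Banach space of real operators which commute with $\theta\mapsto-\theta$ and are
given by bounded holomorphic functions on $\cU$.

\begin{Def}
An operator $\cF\in\cB$ is \emph{admissible} if:
\begin{enumerate}
\item $\cF(\phi,\mu)-L\phi$ vanishes to second order in $\mu$ and the 2-jet of
$\phi$, and
\item $[\partial_\mu m_2]\neq0$ at $\mu=0$, where the principal part of the
linearization of $\cF$ at $(0,\mu)$ is a multiple of
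\begin{equation}\label{e:symbol}
\partial_x^2+m_1\partial_x\partial_\theta+(b+m_2)\partial_\theta^2 .
\end{equation}
\end{enumerate}
\end{Def}

The second condition says that $\mu$ moves the rotation number of the
characteristics.

\begin{Thm}\label{t:cell}
Let $\cF_0$ be admissible. For $\cF\in\cB$ near $\cF_0$, and real even
$\psi\in\cA(\partial I_4)$ near zero, there are an even function
$\phi\in C^\infty(I_4\times S^1)$ and a number $\mu$, depending smoothly on
$(\cF,\psi)$, such that
\[
\cF(\phi,\mu)=0,\qquad\qquad\phi|_{\partial I_4}=\psi .
\]
The function $\phi$ is real analytic. If $\cF$ is also admissible, and $\phi^0$
solves $L\phi^0=0$ with boundary values $\psi$, then
\begin{equation}\label{e:quad}
|\mu|\leq C\|\psi\|_k,\qquad\qquad\|\phi-\phi^0\|_{C^3}\leq C\|\psi\|_k^2 ,
\end{equation}
with $C$ and $k$ independent of $(\cF,\psi)$.
\end{Thm}

\begin{proof}
We use Hamilton's implicit function theorem with quadratic error
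\cite[III.3.3.1]{Ham}, which states the following. Let $\cG(f,\xi)$ be a smooth
tame map between tame spaces with $\cG(f_0,0)=0$. Suppose that
\[
D_\xi\cG\,(\mathcal{V}h)=h+\mathcal{Q}\{\cG,h\},
\]
where $\mathcal{V}(f,\xi)$ and $\mathcal{Q}(f,\xi)$ are smooth tame families of
linear and bilinear maps. Then $\cG(f,\xi)=0$ has a smooth tame solution $\xi(f)$
for $f$ near $f_0$. The solution comes from a Newton scheme started at $0$, so
$\xi(f)=0$ whenever $\cG(f,0)=0$.

We take $f=(\cF,\psi)$ and
$\xi=(u,Y,\mu)\in\cA(I_4)\times\cA(I_0)^2\times\R$. The functions are real for
real $y$, with $u$ and $Y_1$ even and $Y_2$ odd. Put $\Phi={\rm id}+\cE Y$ and
$\phi=u\circ\Phi^{-1}$. By the chain rule,
\[
\cG_1=\cF(\phi,\mu)\circ\Phi
\]
is a holomorphic function of $\mu$ and the 2-jets of $u$ and $\Phi$. It is
therefore defined for complex $y$, without inverting $\Phi$. Let $\cL_1$ be its
linearization in $u$, and write the principal part of $\cL_1$ as a multiple of
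(\ref{e:symbol}), with $y$ in place of $\theta$. Set
\[
\cG_2=(m_1,m_2)|_{I_0},\qquad\cG_3=u|_{\partial I_4}-\psi,\qquad
\cG=(\cG_1,\cG_2,\cG_3).
\]
This map is smooth tame.

Given a variation $(\dot u,\dot Y,\dot\mu)$, introduce the vector field
$V=(D\Phi)^{-1}\cE\dot Y$ and the function $v=\dot u-Vu$. The pair
$(v,V|_{I_0})$ determines $(\dot u,\dot Y)$ tamely. A variation with $v=0$ and
$\dot\mu=0$ is an infinitesimal change of coordinates, under which $\cG_1$ and
the principal symbol change by their Lie derivatives. Hence
\begin{align*}
\dot\cG_1&=\cL_1v+\dot\mu\,\partial_\mu\cG_1+V\cG_1,\\
\dot\cG_2&=-\cC V+(D_u\cG_2)v+\dot\mu\,\partial_\mu\cG_2+\cdots,\\
\dot\cG_3&=v|_{\partial I_4}.
\end{align*}
The dots stand for terms which are linear in $V$ and contain $\cG_2$, or a
derivative of it, as a factor. Discard these terms and $V\cG_1$, and replace
$(m_1,m_2)$ in $\cL_1$ by $(m_1,m_2)-\cE\cG_2$. Each change is an error of the
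permitted form. We solve the resulting system exactly.

After division by its leading coefficient, the modified $\cL_1$ satisfies the
hypotheses of Proposition \ref{p:linear}; its coefficient $c_2$ is odd by
symmetry. So the first and third equations determine $v$ as an affine function
of $\dot\mu$. By Lemma \ref{l:coh}, the second can be solved for $V$ iff one
affine equation for $\dot\mu$ holds. At the base point $\partial_\mu\cG_1=0$, so
the coefficient of $\dot\mu$ there is $[\partial_\mu m_2]\neq0$. It remains
non-zero nearby. This defines $\mathcal{V}$, and Hamilton's theorem gives the
solution.

Next consider the real curves $\Phi(\{x\}\times S^1)$. These curves, and the
2-jets of $\phi$ along them, extend holomorphically to
$|{\rm Im}\,y|\leq\sigma$ with bounds independent of $x$. They are uniformly
non-characteristic, since the coefficient of $\partial_x^2$ in $\cL_1$ is close
to 1. The Cauchy--Kovalevskaya theorem gives analytic solutions with these data,
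uniformly bounded on complex neighbourhoods of uniform size. The equation and
the data determine the Taylor series of any smooth solution along such a curve.
Hence $|D^j\phi|\leq C^{j+1}j!$ everywhere, and $\phi$ is analytic.

Finally, let $\cF$ be admissible. Then $(\phi,\mu)=0$ when $\psi=0$.
Differentiating the equation there shows that the derivative of $\phi$ in the
direction $\psi$ is $\phi^0$. Taylor's formula gives (\ref{e:quad}).
\end{proof}

The boundary values in Theorem \ref{t:cell} will come from the next lemma, which
also fixes $\sigma$.

\begin{Lem}\label{l:trace}
Let $\sigma$ be small, depending only on $\delta$, and let $\cF$ be close to an
admissible operator. Suppose that $\cF(\phi,\mu)=0$ on
$(I_5\setminus I_3)\times S^1$, where $\mu$ and $\|\phi\|_{C^{2,1/4}}$ are small.
Then $\phi|_{\partial I_4}$ extends holomorphically to
$|{\rm Im}\,\theta|<2\sigma$, where it is bounded by
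$C(\|\phi\|_{C^{2,1/4}}+\sup|\cF(0,\mu)|)$. The supremum is over the complex
domain of $(x,\theta)$.
\end{Lem}

\begin{proof}
Let $\vartheta(x)$ equal 1 on $\partial I_4$ and vanish near $\partial I_3$ and
$\partial I_5$. For real $s$, the function
$\phi_s=\phi(x,\theta+s\vartheta(x))$ has the boundary values of $\phi$. It
solves an equation which depends holomorphically on $s$. For complex
$|s|<2\sigma$ the linearization of this equation is close to $L$, and the
Dirichlet problem for $L$ on the two thin elliptic annuli is uniquely solvable.
The implicit function theorem in complex $C^{2,1/4}$ extends $\phi_s$
holomorphically to $|s|<2\sigma$, with the stated bound. On $\partial I_4$ we
have $\phi_s=\phi(x,\theta+s)$.
\end{proof}

\section{Long Weingarten Necks}

We now string together many copies of the annulus of Section 2. The profile $p$
decays geometrically, so the neck is asymptotic to a cylinder. The essential
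point is that the Fourier modes $n\geq2$ decay faster than $p$.

\subsection{The periodic profile}

\begin{Prop}\label{p:floquet}
For a suitable $\delta$ there is a smooth function $b$, of some period $T$, which
equals $2(x^2-1)$ on $I_7$, is positive outside $I_0+T\mathbb{Z}$, and has the
following properties.
\begin{enumerate}
\item The equation $q''+bq=0$ has a positive solution with $q(x+T)=aq(x)$, where
$1/6<a<1/5$.
\item $q'(-1-7\delta)<-3/5$, and $|q'|<4/5$ on $[-1-7\delta,\infty)$.
\item For each $n\geq2$, the equation $L_nv=0$ has a Floquet multiplier of
modulus $\Lambda_n>9$.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $e_n$ and $o_n$ be the even and odd solutions of $v''=2(n^2-1)(x^2-1)v$ with
$e_n(0)=o_n'(0)=1$. The function $e_0$ is convex on $[0,1]$, and then concave as
long as it is positive. So $e_0'$ has a first positive zero $c_*>1$, and $e_0>0$
on $[0,c_*]$. Fix $\delta$ as in Section 2, with $1+7\delta<c_*$ and
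$e_0'(1+7\delta)>0.9\,e_0'(1)$.

Choose $n_0$ so that Lemma \ref{l:osc}(b) holds with the factor $1/10$ for
$n\geq n_0$. For these $n$, property (3) holds for every $b$ of the stated form.
Indeed, let $v$ be a Floquet solution whose multiplier has modulus
$\Lambda\geq1$, with $\max_{\partial I_2}|v|=1$. Then $|v|\leq\Lambda/10$ on
$I_1$ and on $I_1\pm T$, and $|v|$ is convex in between. So $\Lambda\geq10$.

For the other modes we begin with a discontinuous $b$. Given $c<c_*$, let
$b=2(x^2-1)$ on $[-c,c]$ and $b=0$ on $(c,c+l)$, where
\[
l=\frac{1}{(c_*^2-1)(c_*-c)},\qquad\qquad T=2c+l .
\]
The monodromy of $L_n$ has trace $2(e_no_n'+e_n'o_n+l\,e_n'o_n')(c)$. Let
$c\to c_*$, and recall that $e_no_n'-e_n'o_n=1$. If $e_n'(c_*)=0$ the trace tends
to $2-4(n^2-1)$. If $o_n'(c_*)=0$ it tends to $4(n^2-1)-2$. Otherwise its modulus
tends to infinity. For $n=0$ the limit is 6, and for $n\geq2$ its modulus is at
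least 10. Thus, for $c$ near $c_*$, property (3) holds for $2\leq n<n_0$, and
$L_0$ has a Floquet solution $q$ with multiplier $a$ near $3-2\sqrt2$.

The periodic function equal to $e_0$ on $[-c,c]$ and constant on $[c,c+l]$ is a
positive supersolution of $L_0$. By Sturm comparison $q$ has at most one zero.
Its zero set is periodic, so we may take $q>0$. Now $q$ is linear on the two
intervals of length $l$ adjacent to $[-c,c]$, so
$|q'(\pm c)|\leq Cl^{-1}\max_{[-c,c]}q$. Hence, suitably normalized, $q$ tends
to a multiple of $e_0$ in $C^1(I_7)$. Normalize so that $q'(-1)=-3/4$. The local
extreme values of $q'$ are $a^jq'(\pm1)$, and (2) follows.

Finally, fix $c$ and make $b$ smooth and positive outside $I_7+T\mathbb{Z}$ by a
change which is small in $L^1$. This preserves the finitely many open conditions
just obtained.
\end{proof}

\subsection{The model neck}

Fix a function $q_e$ on an interval $[0,x_e]$ which equals $q$ on
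$[0,1+6\delta]$, satisfies $q_e>0>q_e''$ on $(1,x_e)$, and has the form
$C\sin(k(x_e-x))$ near $x_e$. Such a function is obtained by solving
$q_e''=-bq_e$, with $b$ changed to a positive constant soon after $1+6\delta$.

Let $r_0$ be large. Translate the function $p$ of the catenoid in Note
\ref{n:cat} so that it agrees with $q/r_0$ at $x=-1-7\delta$. Its slope is at
least $-1/(2r_0)$, so the two graphs meet in a concave corner. For each integer
$J\geq1$ we can therefore define a smooth function
\[
p=\begin{cases}
\mbox{that of the catenoid},&x\leq-1-8\delta,\\
q/r_0,&-1-6\delta\leq x\leq JT,\\
a^Jq_e(x-JT)/r_0,&JT\leq x\leq JT+x_e,
\end{cases}
\]
with $p''<0$ on the omitted interval. From now on $b=-p''/p$. Let $S_J$ be the
surface (\ref{e:surf}) which continues the catenoid. It meets a horizontal plane
orthogonally along the circle $x=JT+x_e$, which we call the \emph{waist}.

On $x\geq-1-8\delta$ both $p$ and $\int p$ are $O(1/r_0)$, so $r$ and $R$ equal
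$r_0+O(1/r_0)$ there. We fix $r_0$ so large that on this part, for every $J$,
\begin{equation}\label{e:range}
|rp'|<0.81,\qquad\quad\lambda_1>0.95/r_0,\qquad\quad\lambda_2<0.5/r_0 .
\end{equation}
All constants below may depend on $r_0$, but not on $J$.

\begin{Lem}\label{l:generic}
After small changes of $p$ in $(-1-8\delta,-1-6\delta)$ and of $q_e$ in a compact
part of $(1+6\delta,x_e)$, the following hold for every $n\geq2$.
\begin{enumerate}
\item The solution of $L_nv=0$ which is asymptotic to $r^{1-n}$ on the catenoid
does not continue as a decaying Floquet solution.
\item The solution with $v'=0$ at the waist does not continue as a growing
Floquet solution.
\end{enumerate}
\end{Lem}

\begin{proof}
Each condition says that a Wronskian is non-zero, and does not depend on $J$. It
is open, and by Baire's theorem we need only show that it is dense. Suppose that
it fails, with solution $v$. A variation $\dot p$, supported in the relevant
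interval, changes the Wronskian at a rate which is a non-zero multiple of
\[
\int\dot b\,v^2=-\int\dot p\,(\partial_x^2+b)\frac{v^2}{p}
=-2\int\dot p\,p\,\Big(\big((v/p)'\big)^2+n^2b\,(v/p)^2\Big).
\]
Since $b>0$ there, this is non-zero when $\dot p$ is a bump function.
\end{proof}

\subsection{The relation}

Let $P_0$ be a smooth function with $P_0(\lambda_1)=-\lambda_2$ on $S_J$, and
$P_0(\lambda)=\lambda$ for $\lambda\leq0.9/r_0$. These requirements are
compatible by (\ref{e:range}). At the waist $\lambda_1$ and $\lambda_2$ are even
analytic functions of $x-JT-x_e$, and $\lambda_1''\neq0$. So $P_0$ continues
analytically past the largest value of $\lambda_1$, and we use this
continuation. Then $P_0(\lambda_1)+P_0(\lambda_2)=0$ on $S_J$.

Let $P_1$ be a smooth function equal to $1$ for $\lambda\leq0.6/r_0$ and to $-1$
for $\lambda\geq0.8/r_0$.

Next let $\dot q$ solve $\dot q''+b\dot q=-bq$ on $I_6$. For $0\leq j\leq J$,
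deform the part of $S_J$ over $jT+I_6$ by replacing $p$ with
$p+\mu\dot q(x-jT)/r_0$, keeping $R(jT)$ fixed. To first order in $\mu$, this
multiplies $b$ by $1+a^{-j}\mu$, and the displacement is
$\mu\sqrt{1+p^2}\,\partial_\mu R$. Let $\eta_j$ be $\sqrt{1+p^2}\,\partial_\mu R$
times a fixed cutoff function of $x-jT$, equal to 1 near $I_5$ and supported in
the interior of $I_6$. Define $Q_j$, supported in $\lambda_1(jT+I_6)$, by
$Q_j(\lambda_1)=-AL\eta_j$. Our relation is given by
\begin{equation}\label{e:P}
P=P_0+\tau P_1+\sum_{j=0}^J\mu_jQ_j .
\end{equation}
Where both principal curvatures are below $0.6/r_0$ it reads
$\lambda_1+\lambda_2=-2\tau$. Near the part $x\geq-1-8\delta$ of $S_J$ it does
not involve $\tau$.

Take $E=\partial_r$ on that part and $E=p^{-1}\partial_z$ for $r\geq2r_0$. For
$\mu=(\mu_0,\dots,\mu_J)$ let
\[
\cN(\phi,\mu)=A^{-1}\big(P(\lambda_1)+P(\lambda_2)\big),
\]
evaluated on the displacement of $S_J$ by $(\phi+\sum\mu_j\eta_j)E$. For $\tau=0$
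this is $L\phi$ plus terms which are at least quadratic in $(\phi,\mu)$, by
Proposition \ref{p:lin} and the definition of $Q_j$.

\begin{Prop}\label{p:scale}
Translate the $j$th period by $-jT$ and put $\epsilon=a^j$. The operators
$\cF_j(\phi,\mu_j)=\epsilon^{-1}\cN(\epsilon\phi,\epsilon\mu_j)$ belong to a
family which is smooth in $\epsilon\in[0,1]$ and in all the other variables, and
independent of $J$. The same holds on the final piece, with $\epsilon=a^J$. Over
$I_5$ this is a compact family of admissible operators in $\cB$, for a suitable
$\cU$.
\end{Prop}

\begin{proof}
Let $R_\infty>0$ be the limit of $R(jT)$. The $j$th period is given by
$p=\epsilon q/r_0$ and $R=R_\infty+\int_x^\infty p(1+p^2)^{-1/2}$. These
formulae make sense for all $\epsilon\in[0,1]$, and give a cylinder when
$\epsilon=0$. So, on the surface displaced by $\epsilon(\phi+\mu_j\eta_j)$, the
quantities
\[
k_1=(\lambda_1-1/R_\infty)/\epsilon,\qquad\qquad k_2=\lambda_2/\epsilon
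\]
are smooth in all variables up to $\epsilon=0$. On the undisplaced surface
$k_1'=q/(r_0R^2\sqrt{1+p^2})>0$. Hence $\epsilon^{-1}P_0(\lambda_1)$ and
$Q_j(\lambda_1)$ are smooth functions of $(\epsilon,k_1)$. At the waist the same
follows from evenness and $k_1''\neq0$. Near $I_5$ all of these functions are
analytic.

It remains to check the second condition of admissibility. Let $\epsilon>0$ and
$\phi=0$. Over $I_5$, the surface and the relation agree to first order in
$\mu_j$ with the deformed surface of revolution and its own relation. By
Proposition \ref{p:lin}, the principal part is to first order a multiple of
$\partial_{\tilde x}^2+(1+\mu_j)b(\tilde x)\partial_\theta^2$, for a coordinate
$\tilde x=x+O(\mu_j)$. The change of coordinate contributes to
$\partial_{\mu_j}(m_1,m_2)$ an element of the image of $\cC$. By Lemma
\ref{l:coh}, $[\partial_{\mu_j}m_2]=[b]\neq0$. This persists at $\epsilon=0$ by
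continuity.
\end{proof}

We shrink $\cU$ so that the following also holds. For the $j$th operator, the
complex values of $\lambda_1$ on $\cU$ lie in a closed rectangle $\Omega_j$ near
which $P_0$, $P_1$ and all the $Q_i$ are holomorphic. The real parts of the
points of $\Omega_j$ lie in $\lambda_1(jT+I_6)$, so these rectangles are
disjoint. The values of $\lambda_2$ are bounded, with real part below $0.55/r_0$.

\subsection{Uniform estimates}

Truncate $S_J$ at a large radius $r=\rho$. We measure local H\"older norms in the
coordinates $(x,\theta)$ where $r\leq2r_0$, and $(\log r,\theta)$ elsewhere. Let
$W(x)$ be a smooth positive weight which equals $r^{5/2}$ for $r\geq2r_0$, is
comparable to $8^{-x/T}$ elsewhere, and is constant on each $jT+I_5$ and near the
waist. We choose it with $|W''|\leq C|b|W$. Put
\[
\|\phi\|=\sup W^{-1}|\phi|_{C^{2,1/4}},\qquad
\|F\|'=\sup r^4W^{-1}|F|_{C^{1/4}},\qquad\|\mu\|=\max8^j|\mu_j| .
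\]
Given an even function $\psi=\Pi_{\geq2}\psi$ on the circle, we impose the
boundary conditions
\begin{equation}\label{e:bc}
\phi_x=0\mbox{ and }\Pi_{\leq1}\phi=0\mbox{ at the waist},\qquad
\Pi_{\geq2}\phi=r_0\,p\,\psi\mbox{ at }r=\rho .
\end{equation}

\begin{Prop}\label{p:global}
Let $J$ and $\rho$ be large, and let $F$ be even and vanish over each $jT+I_2$.
Then $L\phi=F$ has a unique even solution satisfying (\ref{e:bc}), and
\[
\|\phi\|\leq C\big(\|F\|'+\rho^{-3/2}\|\psi\|_{C^{2,1/4}}\big),
\]
with $C$ independent of $J$ and $\rho$. The corresponding statement holds for the
Dirichlet problem on one annulus $(jT+I_4)\times S^1$.
\end{Prop}

\begin{proof}
Normalize the bracket on the right to be 1. We show that the Fourier coefficients
of a solution satisfy
\begin{equation}\label{e:modes}
|\phi_n|\leq C\langle n\rangle^{-2}W .
\end{equation}
This also gives uniqueness, and hence existence, in each mode.

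Let $n$ be large, and consider a positive maximum of $\pm\phi_n/W$ which equals
$\max|\phi_n|/W$. By Lemma \ref{l:osc}(b) it does not lie in any $jT+I_1$. If it
lies at $r=\rho$, then (\ref{e:modes}) follows from the boundary condition.
Otherwise, reflecting in the waist if necessary, we have at that point
\[
\big((n^2-1)b-W''/W\big)|\phi_n|\leq|F_n|\leq CbW .
\]
This proves (\ref{e:modes}) for all but finitely many $n$, independently of $J$
and $\rho$.

Now fix $n\geq2$. Let $u$ and $v$ solve the homogeneous equation, with $u=0$ at
$r=\rho$, $v'=0$ at the waist, and Cauchy data of unit length at $x=0$. Let
$\rho,J\to\infty$. Up to sign, $u$ tends to a solution of order $r^{1-n}$, and
$v$ tends to a decaying Floquet solution, by Lemma \ref{l:generic}(2). By Lemma
\ref{l:generic}(1), their Wronskian is bounded away from zero and
$|v|\geq c\rho^{1+n}$ at $r=\rho$. Moreover
\[
|u|\leq Cr^{1-n},\quad|v|\leq Cr^{1+n}\quad(x\leq0),\qquad
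|u|\leq C\Lambda_n^{x/T},\quad|v|\leq C\Lambda_n^{-x/T}\quad(x\geq0).
\]
Since $1-n<5/2<1+n$ and $\Lambda_n>8$, variation of parameters gives
(\ref{e:modes}).

For $n=0,1$ we solve an initial value problem from the waist. Homogeneous
solutions grow by at most a factor $C6^k$ over $k$ periods, and at most like
$r^2$ on the catenoid. Since $6<8$ and $2<5/2$, variation of parameters again
gives (\ref{e:modes}).

Summing, $|\phi|\leq CW$. Lemma \ref{l:osc}(b) then bounds all derivatives over
the intervals $jT+I_1$, and Schauder estimates apply elsewhere. On one annulus
the proof is the same, with the low modes controlled by the choice of $\delta$.
\end{proof}

Suppose that $|\tau|\leq C\rho^{-2}$ and that $\|\mu\|$, $\|\phi\|$ and
$\|\tilde\phi\|$ are at most $\rho^{-1}$. Then
\begin{equation}\label{e:nonlin}
\begin{gathered}
\|\cN(0,\mu)\|'\leq C\rho^{-3/2},\\
\|\cN(\phi,\mu)-\cN(\tilde\phi,\mu)-L(\phi-\tilde\phi)\|'
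\leq C\rho^{-1/2}\|\phi-\tilde\phi\| .
\end{gathered}
\end{equation}
On the $j$th period this follows from Proposition \ref{p:scale}, because the
rescaled unknowns have size $C(8a)^{-j}\rho^{-1}$ and $8a>1$. On the catenoid the
term containing $\tau$ has norm at most $C|\tau|\rho^{1/2}$. Also, rescaling a
dyadic annulus of the catenoid to unit size gives a graph of bounded geometry,
with a vertical displacement of size $C\|\phi\|r^{1/2}\leq C\rho^{-1/2}$.

\section{Weingarten Surfaces of Genus $g$}

We are ready to prove:

\vspace{0.1in}
\noindent{\bf Main Theorem}:

{\it Let $g\geq2$. There exist a closed connected embedded real analytic surface
$S\subset\HH^3$ of genus $g$ and a real polynomial $P$ such that
$P(\lambda_1)+P(\lambda_2)=0$ and $P'(\lambda_2)>0$ at every point of $S$. The
same is true in $\R^3$ and in an open hemisphere of $\mathbb{S}^3$.}

\begin{proof}
Put $d_0=\sqrt{(g-1)/2}$ and $\rho_0=\frac14d_0\sin(\pi/g)$. For large $J$, and
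parameters $d\in[d_0/2,2d_0]$ and $t\in[1/2,2]$, set
\[
\ell=\sqrt{r_0JT},\qquad\quad\rho=\rho_0\ell,\qquad\quad\tau=\frac{t}{JT}.
\]
Write the points of $\R^3=\mathbb{C}\times\R$ as $(\ell\zeta,z)$. All surfaces
will be invariant under the group $\mathfrak{G}$ generated by $z\mapsto-z$,
$\zeta\mapsto\bar\zeta$ and $\zeta\mapsto e^{2\pi i/g}\zeta$. Place $S_J$ with
its axis at $\zeta=d$ and its waist in the plane $z=0$. It lies in the solid
cylinder over the disc $\mathbb{D}=\{|\zeta-d|\leq\rho_0\}$, and the $g$ images
of this cylinder are disjoint. We shall join the $2g$ images of $S_J$ to the
sphere of radius $1/\tau$ about the origin.

For a graph $z=r_0U(\zeta)$ with downward normal, the equation
$\lambda_1+\lambda_2=-2\tau$ is
\begin{equation}\label{e:cmc}
{\rm div}\frac{\nabla U}{\sqrt{1+r_0^2\ell^{-2}|\nabla U|^2}}=2t .
\end{equation}
The limiting shape near the south pole will be
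\[
U_\infty=\tfrac12t|\zeta|^2-\log|\zeta^g-d^g| .
\]
Let $K-1$ be the largest $C^{2,1/4}$ norm of
$\Pi_{\geq2}(U_\infty|_{\partial\mathbb{D}})$ as $(d,t)$ varies. Let $\cK$ be the
closed convex set of all $(F,\mu,\psi,d,t)$ with $d,t$ as above and
\[
\|F\|'\leq\rho^{-3/2},\qquad\quad\|\mu\|\leq\rho^{-1},\qquad\quad
\|\psi\|_{C^{2,1/4}}\leq K .
\]
Here $F$ and $\psi=\Pi_{\geq2}\psi$ are even, and $F$ vanishes except over the
sets $jT+(I_3\setminus I_2)$. We define a map of $\cK$ into itself whose fixed
points give solutions. Terms $o(1)$ tend to zero as $J\to\infty$, uniformly on
$\cK$.

\vspace{0.1in}
\noindent\emph{Step 1: the neck.}
Let $\chi$ be a fixed cutoff function of $x-jT$ in each period, equal to 1 on
$jT+I_2$ and to 0 outside the intervals $jT+I_3$. Put
\[
\tilde\cN(\phi,\mu)=\chi L\phi+(1-\chi)\cN(\phi,\mu).
\]
By Proposition \ref{p:global}, (\ref{e:nonlin}) and the contraction principle,
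the equation $\tilde\cN(\phi,\mu)=F$ has a solution satisfying (\ref{e:bc}). It
depends continuously on the point of $\cK$, and $\|\phi\|\leq C\rho^{-3/2}$.

For $r\geq2r_0$ the displaced surface is the graph of
\[
U^{\rm in}={\rm const}-{\rm arccosh}(r/r_0)+\phi/(r_0p).
\]
The last term is bounded by $C|\zeta-d|^{3/2}$, with corresponding bounds in
$C^{2,1/4}$. Equation (\ref{e:cmc}) holds for $r\geq C$. So there are constants
$U_J=-(1+o(1))JT/r_0$ with the following property. Any sequence with
$J\to\infty$ has a subsequence along which $(d,t)$ converges and
\begin{equation}\label{e:inner}
U^{\rm in}-U_J\;\longrightarrow\;-\log|\zeta-d|+\tfrac12t|\zeta-d|^2+h
\end{equation}
in $C^2$ on compact subsets of $\mathbb{D}\setminus\{d\}$. Here $h$ is harmonic
and $O(|\zeta-d|^{3/2})$. Thus $h$ is harmonic in the whole disc, and it vanishes
at the centre together with its gradient.

\vspace{0.1in}
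\noindent\emph{Step 2: the annuli of mixed type.}
Over $jT+(I_5\setminus I_3)$ we have $\cN(\phi,\mu)=0$. Rescale as in
Proposition \ref{p:scale}, and put $s_j=(8a)^{-j}\rho^{-3/2}$. The rescaled
$\phi$ and the square of the rescaled $\mu_j$ are $O(s_j)$. By Lemma
\ref{l:trace}, the rescaled values of $\phi$ on $jT+\partial I_4$ are $O(s_j)$ in
every norm of $\cA(\partial I_4)$. They vary continuously in this space, by
Vitali's theorem.

Apply Theorem \ref{t:cell}. Its constants are uniform in $j$, since the $\cF_j$
lie in a compact family. Scaling back, we obtain a number $\hat\mu_j$ and an
analytic function $\phi_j$ on $(jT+I_4)\times S^1$ with the same boundary values
as $\phi$, such that $\cN(\phi_j,\hat\mu_j)=0$. Let $\phi_j^0$ solve
$L\phi_j^0=0$ with these boundary values, and put
\[
\tilde\phi_j=\chi\phi_j^0+(1-\chi)\phi_j,\qquad\qquad
\hat F=\tilde\cN(\tilde\phi_j,\hat\mu_j)\quad\mbox{over }jT+I_4 .
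\]
Then $\hat F$ vanishes except over $jT+(I_3\setminus I_2)$, and we extend it by
zero. By (\ref{e:quad}) its rescaled $C^1$ norm is $O(s_j^2)$. Therefore
\begin{equation}\label{e:inside}
\|\hat F\|'\leq C\rho^{-3},\qquad\qquad\|\hat\mu\|\leq C\rho^{-3/2},
\end{equation}
and for fixed $J$ the functions $\hat F$ form a relatively compact set.

\vspace{0.1in}
\noindent\emph{Step 3: the sphere.}
Let $\vartheta$ be a radial cutoff function on $\mathbb{D}$, equal to 0 for
$|\zeta-d|\leq\rho_0/4$ and to 1 for $|\zeta-d|\geq\rho_0/2$. Fill in the hole by
$\tilde U=U_J+\vartheta(U^{\rm in}-U_J)$. Let $f(\zeta)$ be the value of
$\tau^{-1}(P(\lambda_1)+P(\lambda_2))$ on the graph of $\tilde U$. It is bounded
in $C^{1/4}(\mathbb{D})$ and vanishes for $|\zeta-d|\geq\rho_0/2$. By vertical
projection and the action of $\mathfrak{G}$, regard $f$ as a function on the
sphere of radius $1/\tau$, supported in $2g$ discs.

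Rescale this sphere to unit radius. Displace it by $vZ$, where $Z$ is a fixed
invariant transverse vector field which is vertical near the poles. With the
outward normal, we solve
\begin{equation}\label{e:outer}
\lambda_1+\lambda_2+2=f .
\end{equation}
The left side is a smooth map from a neighbourhood of zero in the Sobolev space
$W^{2,3}$ to $L^3$. Its linearization is $\Delta+2$, applied to the normal
component of $vZ$. This is invertible on invariant functions, because no
non-zero linear function is invariant. The support of $f$ lies within distance
$C/\ell$ of the poles, so $\|f\|_{L^3}\leq C\ell^{-2/3}$. Hence (\ref{e:outer})
has a unique small invariant solution. It differs from the solution of the linear
problem by $O(\ell^{-4/3})$ in $W^{2,3}$, and so in $C^1$.

Scaling back gives an embedded sphere $S^{\rm out}$. By Schauder estimates its
principal curvatures are $O(\tau\ell^{1/4})$. So it satisfies
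$P(\lambda_1)+P(\lambda_2)=\tau f$.

Near the south pole $S^{\rm out}$ is the graph of a function $U^{\rm out}$, and
its slope is $r_0\ell^{-1}\nabla U^{\rm out}$. The nonlinear correction therefore
contributes $O(\ell^{-1/3})$ to $\nabla U^{\rm out}$. The Green's function of
$\Delta+2$ is $(2\pi)^{-1}\log({\rm dist})$ plus a Lipschitz function. It
follows that, on bounded sets and up to $o(1)$, $\nabla U^{\rm out}$ is the
gradient of $\frac12t|\zeta|^2$ plus the logarithmic potentials of
$\Delta\tilde U-2t$ and its rotations.

In the limit (\ref{e:inner}), the function
$\tilde U-U_J-\frac12t|\zeta-d|^2-h$ has Laplacian $\Delta\tilde U-2t$, and it
equals $-\log|\zeta-d|$ for $|\zeta-d|\geq\rho_0/2$. Extended to the plane by
this formula, it is the potential in question. With interior estimates for
(\ref{e:cmc}) we conclude that
\begin{equation}\label{e:outlim}
U^{\rm out}=U_\infty+{\rm const}+o(1)\qquad
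\mbox{in $C^3$ near }\partial\mathbb{D},
\end{equation}
where the constant is $-(1+o(1))/(r_0\tau)$.

Put $\hat\psi=\Pi_{\geq2}(U^{\rm out}|_{\partial\mathbb{D}})$. By
(\ref{e:outlim}) these functions form a relatively compact set, and
$\|\hat\psi\|_{C^{2,1/4}}\leq K-1/2$ for large $J$. Define $\nu_0$ and $\nu_1$ by
\[
\Pi_{\leq1}(U^{\rm out}-U^{\rm in})|_{\partial\mathbb{D}}=\nu_0+\nu_1\cos\theta .
\]
The difference between $U_\infty$ and the limit in (\ref{e:inner}) is harmonic in
$\mathbb{D}$, with gradient $td-(g-1)/(2d)$ at the centre. Therefore
\begin{equation}\label{e:balance}
\nu_0=\frac{JT}{r_0}\Big(1-\frac1t+o(1)\Big),\qquad\qquad
\nu_1=\rho_0\Big(td-\frac{d_0^2}{d}\Big)+o(1).
\end{equation}
For large $J$, then, $\nu_0$ is negative at $t=1/2$ and positive at $t=2$.
Likewise $\nu_1$ is negative at $d=d_0/2$ and positive at $d=2d_0$.

\vspace{0.1in}
\noindent\emph{Step 4: the fixed point.}
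Fix a large $J$. Let $\hat d$ and $\hat t$ be the points of the two parameter
intervals nearest to $d-\nu_1$ and $t-\nu_0$. The map
\[
(F,\mu,\psi,d,t)\longmapsto(\hat F,\hat\mu,\hat\psi,\hat d,\hat t)
\]
is continuous and sends $\cK$ into a compact subset of itself. By Schauder's
theorem it has a fixed point. There $\nu_0=\nu_1=0$, because of the signs just
found.

At the fixed point, $\phi$ and $\tilde\phi_j$ are small solutions of the same
Dirichlet problem for $\tilde\cN(\cdot,\mu)=F$ over $jT+I_4$. They coincide, by
(\ref{e:nonlin}) and the last part of Proposition \ref{p:global}. In particular
$\phi=\phi_j$ over $jT+(I_4\setminus I_3)$. Replacing $\phi$ by $\phi_j$ over each
$jT+I_4$, we obtain a solution of $\cN=0$ on the whole neck.

Similarly, the graphs of $\tilde U$ and $U^{\rm out}$ over $\mathbb{D}$ have the
same mean curvature and the same boundary values. They coincide by the maximum
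principle. So $U^{\rm in}=U^{\rm out}$ near $\partial\mathbb{D}$.

Remove from $S^{\rm out}$ its intersection with the $g$ solid cylinders, which
consists of $2g$ discs, and insert the $2g$ images of the displaced $S_J$. Since
$\phi_x=0$ at the waist, they join in pairs to form $g$ annuli of class
$C^{2,1/4}$. Each annulus is embedded, being a small displacement of the doubled
model, and it lies in its own cylinder. The result is a closed embedded surface
of genus $g$ in $\R^3$ satisfying $P(\lambda_1)+P(\lambda_2)=0$. So far $P$ is
only smooth.

\vspace{0.1in}
\noindent\emph{Step 5: polynomial relations and space forms.}
Keep $J$ fixed. Take a compact real interval whose interior contains all the
principal curvatures that occur above. Let $\Omega$ be the union of this
interval, the rectangles $\Omega_j$, and one more rectangle in
$\{{\rm Re}\,\lambda\leq0.55/r_0\}$. The last is chosen to contain the part of
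the interval in that half-plane and the complex values of $\lambda_2$ on $\cU$.
We may take $\Omega$ symmetric about the real axis, and its complement is
connected.

The functions $P_0$, $P_1$ and $Q_j$ are smooth on the interval and holomorphic
near the rectangles. Apply Mergelyan's theorem to their fifth derivatives and
integrate. This gives real polynomials which approximate them uniformly on
$\Omega$, together with five derivatives. Use these polynomials in (\ref{e:P}).
At the same time, compute all principal curvatures in the metric
\[
\frac{|dX|^2}{(1+\kappa|X|^2/4)^2},
\]
which is $\mathfrak{G}$-invariant and has constant curvature $\kappa$. Let
$|\kappa|$ and the approximation error tend to zero. The new operators converge
to the old ones in $C^3$, as functions of the position and the 2-jet. This
includes neighbourhoods of umbilics, where the polynomials converge on a complex
neighbourhood of the eigenvalues. Over each $jT+I_5$ the operators converge in
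$\cB$.

Repeat Steps 1--4 with the new operators. The contraction in Step 1 persists. In
Step 2 the $j$th operator now depends slightly on $d$, $t$ and the $\mu_i$ with
$i\neq j$. We hold these at their values at the given point of $\cK$, both in
solving for $(\phi_j,\hat\mu_j)$ and in defining $\hat F$. Lemma \ref{l:trace}
and the existence part of Theorem \ref{t:cell} apply to operators close to
admissible ones. In Step 3 we solve $P(\lambda_1)+P(\lambda_2)=\tau f$ by the
implicit function theorem in $C^{2,1/4}$, starting from the old $S^{\rm out}$.
The linearization there is invertible on $W^{2,3}$, and hence on $C^{2,1/4}$,
uniformly on $\cK$.

Thus the new $\hat F$, $\hat\mu$, $\hat\psi$, $\nu_0$ and $\nu_1$ converge to the
old ones, uniformly on $\cK$. For $\hat F$ and $\hat\mu$ this uses the relative
compactness of the boundary values in $\cA(\partial I_4)$. The new map is compact
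for the same reasons as before. The bounds (\ref{e:inside}), the bound on
$\hat\psi$ and the signs in (\ref{e:balance}) all leave a positive margin. So the
new map also sends $\cK$ into itself, and it has a fixed point with
$\nu_0=\nu_1=0$.

Both uniqueness arguments of Step 4 remain valid. In the second, the difference
of the two graphs satisfies a linear uniformly elliptic equation with bounded
coefficients. Its coefficient of order zero tends to zero, so the Dirichlet
problem still has only the trivial solution.

For all small $|\kappa|$ we have obtained a closed embedded surface $S$ of genus
$g$ and class $C^{2,1/4}$, with $P(\lambda_1)+P(\lambda_2)=0$ for a polynomial
$P$. Over the intervals $jT+I_4$ it is analytic by Theorem \ref{t:cell}. Away
from the intervals $jT+I_3$ it solves an analytic elliptic equation, so it is
analytic there too. Everywhere $\lambda_2<0.55/r_0$, and so $P'(\lambda_2)$ is
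close to 1.

Finally, take $\kappa<0$, $\kappa=0$ or $\kappa>0$ and rescale the metric. This
places $S$ in $\HH^3$, in $\R^3$ or in an open hemisphere.
\end{proof}

\section{Consequences}

Spheres and tubes about circles provide examples of genus 0 and 1. The Main
Theorem therefore completes the topological classification:

\begin{Cor}
A closed connected surface embeds in $\HH^3$, or in $\R^3$, as a real analytic
Weingarten surface iff it is orientable.
\end{Cor}

Combining it with the characterization in \cite{GG}, we obtain:

\begin{Cor}
For every $g\geq2$ there is a closed immersed real analytic Lagrangian surface of
genus $g$ in $\mathbb{L}(\HH^3)$ which is orthogonal to an embedded surface in
$\HH^3$, and whose induced metric is Lorentz and flat on an open dense set.
\end{Cor}

\begin{proof}
Take the normal congruence of $S$. Since $S$ is analytic and is not a sphere, its
non-umbilic points are dense. There $d\lambda_1\wedge d\lambda_2=0$, because
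$P'(\lambda_2)\neq0$. By \cite{GG} the induced metric is Lorentz and flat at
these points.
\end{proof}

\begin{Note}
If $P'$ is positive on an interval containing all the principal curvatures, then
Alexandrov's theorem forces a closed embedded solution to be a round sphere. The
Main Theorem shows that positivity of $P'$ at the smaller principal curvature is
not enough. Our polynomial depends on $g$, and the proof gives no bound for its
degree.
\end{Note}

\end{document}
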